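\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\Kbm}{\overline{\mathcal{M}}_{0,0}(X,e)}
\newcommand{\kbm}{\overline{M}_{0,0}(X,e)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Env}{Env}

\begin{document}

\title[Rational surfaces]{Rational surfaces and spaces of rational curves
on very general Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

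\begin{abstract}
Let $X\subset\PP^n$ be a very general complex hypersurface of degree $d$,
where $d$ is large in terms of $\epsilon>0$, and let
$e\leq 2^{\epsilon d/70}$. If $4n\leq(1-\epsilon)d^2$, we prove that no
uniruled subvariety of the Kontsevich space $\Kbm$ is sweeping. If
$6n\leq(1-\epsilon)d^2$, we prove that the space of rational curves of
degree $e$ on $X$ is algebraically hyperbolic. The curves may have
arbitrary singularities, and the constants $4$ and $6$ are optimal. In
the second range every rational surface mapping generically finitely to
$X$ has degree and Picard number exponential in $d$. This establishes
Koll\'ar's proposed obstruction to unirationality up to exponential
degree. Whether $X$ is unirational is not decided.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^n$, $n\geq3$, be a very general complex hypersurface of
degree $d$. Denote by $\Kbm$ the stack of genus $0$ stable maps to $X$ of
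degree $e$, and by $\kbm$ its coarse moduli space. Call a stable map
\emph{birational} if its domain is irreducible and maps birationally to
its image. Following Starr \cite{S}, an integral closed substack is
\emph{sweeping} if its general point is a birational stable map and its
curves cover $X$.

Starr proved that $\Kbm$ has canonical singularities when $d+e\leq n$,
and that its canonical class is big in many cases where $d^2>n+1$. For
later work on the singularities see \cite{GH}. These results concern the
whole moduli space. The problem behind them concerns all of its
subvarieties.

\begin{ques}\label{ques-main}
For which $(n,d,e)$ does $\Kbm$ have a uniruled sweeping substack? For
which does it contain a rational curve meeting the birational locus?
\end{ques}

Planes give obvious examples, for every $e$. Put
\begin{equation}\label{eq-theta}
\Theta=(d+1)(d+2)-6n+12,\qquad \Theta'=(d+1)(d+2)-4n+6 .
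\end{equation}
Let $d\geq3$. By \cite{DM}, $X$ contains a plane if $\Theta\leq0$. The
same result, applied to the scheme of lines through a point, shows that
planes cover $X$ if $\Theta'\leq0$. Our main theorem says that these two
thresholds are asymptotically the true ones, for all $e$ up to an
exponential function of $d$. As usual, $\mc H$ is the divisor class of
curves meeting a linear space of codimension $2$.

\begin{thm}\label{thm-main}
Let $a\geq3$ be an integer and let $e\leq 2^a/(4a)$.
\begin{enumerate}
\item If $d^2\geq4n+66ad$, then no sweeping substack of $\Kbm$ is covered
by curves of geometric genus $0$ or $1$. In particular none is uniruled.
\item Suppose that $d^2\geq6n+66ad$. Let $B\to\kbm$ be a nonconstant
morphism from a smooth projective curve of genus $g$, with image meeting
the birational locus. Then
\[
2g-2\ \geq\ \frac de\,\mc H\cdot B\ >\ 0 .
\]
\end{enumerate}
\end{thm}

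The method also bounds two other measures of the complexity of a rational
surface. Here nothing is assumed about the degree of a ruling.

\begin{thm}\label{thm-surf}
Let $a\geq3$ be an integer.
\begin{enumerate}
\item If $d^2\geq4n+66ad$, then every rational surface in $X$ of degree at
most $2^a/(7a^2)$ is a plane.
\item If $d^2\geq6n+66ad$, then no smooth projective rational surface of
Picard number at most $2^a/d^2$ has a generically finite morphism to $X$.
\end{enumerate}
\end{thm}

Throughout, ``generically finite'' means generically finite onto the
image. If $4n\leq(1-\epsilon)d^2$, resp.\ $6n\leq(1-\epsilon)d^2$, we can
take $a=\lfloor\epsilon d/66\rfloor$. For large $d$ all three bounds then
exceed $2^{\epsilon d/70}$. We have not tried to optimize the constant $66$.

\subsection{Koll\'ar's approach}

Koll\'ar \cite{K2} proposed to show that some Fano varieties are not
unirational by showing that they are not swept by rational surfaces. By
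\cite[Section 1.1]{S}, this amounts to excluding uniruled sweeping
substacks of $\Kbm$ for \emph{every} $e$. We fall short of that. What
Theorem~\ref{thm-main} gives for unirationality is the following.

\begin{cor}\label{cor-main}
If $a\geq3$ and $d^2\geq4n+66ad$, then no dominant rational map
$\PP^{n-1}\dashrightarrow X$ is given by forms of degree at most
$2^a/(4a)$.
\end{cor}

The closest earlier results are these. Riedl and Yang \cite{RY} treated
$e=1$: the space of lines on $X$ contains no rational curve if
$6n<d^2+3d+6$. Beheshti and Starr \cite{BS} considered arbitrary smooth
hypersurfaces with $d=n\geq5$. They excluded uniruled sweeping substacks
whose general member is smooth and $(n-1)$-normal, which covers all
smooth curves of degree $e\leq n+1$. Beheshti \cite{B} proved that
sweeping \emph{components} are not uniruled if $(n+1)/2\leq d\leq n-3$.
Beheshti and Riedl \cite{BR1} excluded rational surfaces ruled by smooth
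curves of low degree.

In \cite{BR2} the same authors excluded generically finite morphisms from
the members of a fixed $k$-dimensional family of rational surfaces, when
$n\geq d>\frac{2-\sqrt2}{2}(3n+k+1)+2$. In Item (2) of
Theorem~\ref{thm-surf}, $d$ need only be of order $\sqrt n$, and the
number of moduli may be exponential in $d$. For fixed $\alpha$, large $n$
and $d\geq0.88n$, they also excluded rational surfaces with
$K_S\cdot H\leq\alpha H^2$, where $H$ is the hyperplane class.
Corollary~\ref{cor-ruled} below does this whenever $\Theta>11\alpha+33$.

\subsection{Detailed summary}

The proof compares two bounds for the ratio $K_S\cdot H/H^2$ of a surface
$S\to X$ ruled over a curve of genus at most $1$. The lower bound is about
$\Theta/11$, and holds for every uniruled surface. The upper bound is
about $6ad$, and holds when the rulings have degree at most $2^a/(4a)$.
Both bounds come from differentiating with respect to the coefficients of
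the equation of $X$, an idea due to Clemens, Ein and Voisin \cite{C,E,V}.

Section~\ref{sec-init} contains elementary estimates for products of
linear systems, proved with flag filtrations as in \cite{O}.
Section~\ref{sec-polar} proves the lower bound. Its main result is
Theorem~\ref{thm-polar}, a sharp inequality for the polar degrees of any
surface in $X$. We reduce modulo $p$, pull the normal bundle back by
Frobenius, and count sections of a twist. Frobenius pullback was applied
to rational surfaces in hypersurfaces in \cite[Section 3]{BR2}. Our twist
is the one used to construct lim Ulrich sheaves in \cite{M,IMW}.

A bound for the regularity of the rulings gives an upper bound for the
ratio; normality plays a similar part in \cite{BS,B}. The difficulty is
that a member of an arbitrary subvariety of $\Kbm$ might have regularity
close to $e$. Theorem~\ref{thm-reg} shows that, for its hyperplane
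sections, the regularity is at most $3ad$. In Section~\ref{sec-proj} we
write the curve as a graph over a projection to $\PP^s$ with $s\leq3a$.
In Section~\ref{sec-reg} we show that, if the regularity were large, this
graph would have too few moduli to follow all deformations of $X$.
Section~\ref{sec-proof} combines the two bounds.

\begin{hyp}\label{hyp}
From now on $X=\{F=0\}$, where the coefficients of $F$ are algebraically
independent over $\QQ$.
\end{hyp}

\begin{notat}\label{notat-der}
Denote by $V$ the space of linear forms on $\PP^n$, and by $V_\QQ$ the
forms with rational coefficients. The Hilbert function of a subvariety
$Y\subset\PP^n$ is $h_Y$. Denote by $\mc D$ the $\CC$-vector space of
derivations of the field $\CC$. For $\partial\in\mc D$ and a polynomial
$P$, let $P^\partial$ be obtained by applying $\partial$ to the
coefficients. This operation extends to rational functions, and it
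commutes with changes of coordinates defined over $\QQ$. By
Hypothesis~\ref{hyp}, the linear map
\begin{equation}\label{eq-onto}
\mc D\to\Sym^dV,\qquad\partial\mapsto F^\partial
\end{equation}
is surjective.
\end{notat}

\section{Products of linear systems}\label{sec-init}

Let $Y$ be a normal projective variety of dimension $r\in\{1,2\}$, let
$H$ be an ample divisor, and let $L\subset H^0(Y,H)$ be base-point-free.
Denote by $R_k\subset H^0(Y,kH)$ the image of $\Sym^kL$. The product of
two spaces of sections means the span of the products of their elements.

\begin{notat}
Choose general $y_0,\dots,y_r\in L$. Then $Z=\{y_1=\dots=y_r=0\}$ consists
of $H^r$ reduced points, at which $y_0\neq0$. For a subspace
$U\subset H^0(Y,kH)$ and $\alpha\in\mathbb N^{r+1}$ with $|\alpha|=k$,
define $U_\alpha\subset\CC^Z$ as follows.

If $r=1$, then $U_{(k-i,i)}$ consists of the restrictions to $Z$ of the
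functions $u/(y_0^{k-i}y_1^i)$, for $u\in U$ divisible by $y_1^i$. If
$r=2$, then $D=\{y_2=0\}$ is a smooth connected curve. Let $U^j$ consist
of the restrictions to $D$ of $u/y_2^j$, for $u\in U$ divisible by
$y_2^j$, and put $U_{(k-i-j,i,j)}=(U^j)_{(k-i-j,i)}$.
\end{notat}

The spaces $U_\alpha$ increase with $U$. They are the graded pieces of a
finite filtration of $U$, since negative multiples of $H$ have no
sections. Writing $\varepsilon_i$ for the standard basis vectors, we have
\begin{equation}\label{eq-init}
\dim U=\sum_\alpha\dim U_\alpha,\qquad
(y_iU)_{\alpha+\varepsilon_i}=U_\alpha .
\end{equation}

\begin{lem}\label{lem-surf}
Suppose that $r=2$.
\begin{enumerate}
\item We have $\dim R_k\leq\binom{k+2}2H^2$.
\item If the image of $Y$ under $L$ is not a plane, then for every
$U\subset H^0(Y,H)$ and $j\geq0$,
\[
\dim UR_{j+1}\geq\tfrac14(j+1)(j+2)\dim U .
\]
\end{enumerate}
\end{lem}

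\begin{proof}
Item (1) follows from \eqref{eq-init}. For Item (2) assume that $U\neq0$,
and put $w=\dim(UL)_{(2,0,0)}$. Since $Z$ is general, some element of $U$
vanishes nowhere on $Z$. Also $Z$ has at least two distinct images under
$L$. Therefore $w\geq2$. The spaces $U_{(0,1,0)}$ and $U_{(0,0,1)}$
consist of constants, and $\dim U_{(1,0,0)}\leq w$. So
$\dim U\leq w+2\leq2w$. Multiplying $UL$ by the monomials of degree $j$ in
$y_0,y_1,y_2$ and using \eqref{eq-init} gives
$\dim UR_{j+1}\geq\binom{j+2}2w$.
\end{proof}

\begin{lem}\label{lem-curve}
Suppose that $Y=\PP^1$ and $\deg H=e$. Put $M=H^0(\PP^1,\OO(e-1))$, and
let $b\geq0$ be an integer.
\begin{enumerate}
\item Let $W\subset R_k^{\oplus J}$ be a subspace with $\dim MW\leq be$.
Then for every $m\geq k$,
\[
\dim W\leq\frac{b}{m-k+1}\dim R_m .
\]
\item Let $U\subset R_k$ be a subspace with $\dim MU\leq be$, where
$b\leq k$. Then $U$ has codimension at least $\dim R_{k-b}$ in $R_k$.
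\end{enumerate}
\end{lem}

\begin{proof}
For $U\subset R_k$ let $\nu(U)$ be the number of nonzero spaces
$U_\alpha$. We claim that, for a general choice of $y_0,y_1$,
\begin{equation}\label{eq-nu}
\dim MU\geq e\,\nu(U).
\end{equation}
Fix the pencil $\langle y_0,y_1\rangle$ and an integer $i$. Consider the
points $z$, lying in a reduced member $Z_z$ of the pencil, for which some
$u\in U$ has order at least $i$ along $Z_z$ and order exactly $i$ at $z$.
They form a constructible subset of $\PP^1$, which is finite or cofinite.
So for a general member $Z$, the space $U_{(k-i,i)}$ is either zero or
contained in no coordinate hyperplane of $\CC^Z$. In the second case
choose $u_i\in U$ of order exactly $i$ at every point of $Z$. In a
relation $\sum g_iu_i=0$ with $g_i\in M$, the first nonzero $g_i$ would
vanish at the $e$ points of $Z$. This is impossible, which proves
\eqref{eq-nu}.

For Item (1), let $W_j\subset R_k$ consist of the $j$th coordinates of
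those elements of $W$ whose earlier coordinates vanish. Then
$\dim W=\sum\dim W_j$ and $\dim MW\geq\sum\dim MW_j$. By \eqref{eq-nu},
$\sum\nu(W_j)\leq b$. Thus $\dim W\leq bw$, where
$w=\max_\alpha\dim(R_k)_\alpha$. By \eqref{eq-init},
$\dim R_m\geq(m-k+1)w$.

For Item (2), \eqref{eq-nu} gives integers $0\leq i_0<\dots<i_{k-b}\leq k$
with $U_{(k-i_j,i_j)}=0$. Necessarily $j\leq i_j\leq j+b$. So
$(R_k)_{(k-i_j,i_j)}$ contains $(R_{k-b})_{(k-b-j,j)}$. Now sum over $j$.
\end{proof}

\section{Polar degrees of surfaces in $X$}\label{sec-polar}

\subsection{An inequality for vector bundles}

Let $S$ be a smooth, connected, projective complex surface. Let
$S\to\PP^2$ be a generically finite morphism, given by sections
$y_0,y_1,y_2$ of $\OO_S(H)$.

\begin{prop}\label{prop-frob}
Let $\mc N$ be a vector bundle of rank $r\geq1$ on $S$ such that
$\mc N(-H)$ is globally generated, and put $\Gamma=c_1(\mc N(-H))$. Let
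$\psi:\mc N\to\OO_S(dH)$ be a sheaf map. Assume the following, for some
integers $0\leq l\leq d$ and $\sigma\geq0$.
\begin{enumerate}
\item For some nonzero $P\in H^0(S,(d-l)H)$, the space $\psi(H^0(\mc N))$
contains $P\cdot\Sym^l\langle y_0,y_1,y_2\rangle$.
\item The kernel of $\psi$ has $\sigma$ global sections which are linearly
independent at the generic point.
\end{enumerate}
Then
\[
\Gamma^2+5H\cdot\Gamma\geq\bigl((l+1)(l+2)+2\sigma-6r\bigr)H^2 .
\]
\end{prop}

\begin{proof}
Put $\delta=H^2$ and $\mu=\binom{l+2}2$. Consider the double cover
\[
\PP^1\times\PP^1\to\PP^2,\qquad(\xi,\eta)\mapsto[1:\xi+\eta:\xi\eta].
\]
After a general linear change of $y_0,y_1,y_2$, its branch conic pulls
back to a smooth divisor on $S$. So
$S'=S\times_{\PP^2}(\PP^1\times\PP^1)$ is a smooth connected double cover
of $S$, of degree $\delta$ over $\PP^1\times\PP^1$. Let $A_1,A_2$ be the
pullbacks of $\OO(1,0),\OO(0,1)$. The covering involution exchanges them,
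and $A_1+A_2=H$. Hence on $S'$,
\begin{equation}\label{eq-numbers}
A_i^2=0,\quad A_1\cdot A_2=\delta,\quad
A_i\cdot\Gamma=(H\cdot\Gamma)_S,\quad\Gamma^2=2(\Gamma^2)_S .
\end{equation}

We choose the following data on $S'$. Let $m_1,\dots,m_\mu$ be the
monomials of degree $l$ in $y_0,y_1,y_2$, and let $\nu_i$ be sections of
$\mc N$ with $\psi(\nu_i)=Pm_i$. Let $\tau_1,\dots,\tau_\sigma$ be as in
Item (2). For a fixed $c\gg0$, choose $g_1,\dots,g_\delta\in H^0(S',cH)$
linearly independent over $\CC(\xi,\eta)$. Finally, $r-1$ general sections
of $\mc N(-H)$ on $S'$ give a complex
\begin{equation}\label{eq-complex}
0\to\OO(H)^{\oplus(r-1)}\to\mc N\to\OO(H+\Gamma)\to0
\end{equation}
which is exact outside a finite set.

Spread these data out over a finitely generated ring, and specialize to an
algebraically closed field $\Bbbk$ of characteristic $p>0$. We may
preserve all the properties listed, as well as the global generation of
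$A_1$, $A_2$ and $\Gamma$. Let $q$ be a power of $p$ and let $\Phi$ be the
absolute $q$-power Frobenius of $S'$. Put
\[
\mc L=\OO\bigl((q-1)A_1+(2q-1)A_2+cH\bigr).
\]
Let $W\subset H^0(\mc L)$ be spanned by the $2q^2\delta$ sections
$g_t\xi^i\eta^j$ with $0\leq i<q$ and $0\leq j<2q$. These sections are
linearly independent over the field
$K=\Bbbk\bigl((\xi+\eta)^q,(\xi\eta)^q\bigr)$, because $1,\eta^q$ is a
basis of $\Bbbk(\xi^q,\eta^q)$ over $K$.

We claim that the map
\[
W^{\oplus(\mu+\sigma)}\to H^0(S',\Phi^*\mc N\otimes\mc L),\qquad
(w_i,w'_j)\mapsto\sum w_i\Phi^*\nu_i+\sum w'_j\Phi^*\tau_j
\]
is injective. Applying $\Phi^*\psi$ to a relation gives
$\sum w_i(m_i/y_0^l)^q=0$. The functions $(m_i/y_0^l)^q$ lie in $K$ and
are linearly independent over $\Bbbk$. So every $w_i$ is zero. The
$\Phi^*\tau_j$ are generically independent, so every $w'_j$ is zero too.

The pullback of \eqref{eq-complex} by $\Phi$ is again exact outside a
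finite set, and sections of vector bundles extend across finite sets.
Therefore
\[
2q^2\delta(\mu+\sigma)\leq(r-1)\,h^0\bigl(\mc L(qH)\bigr)
+h^0\bigl(\mc L(qH+q\Gamma)\bigr).
\]
The class of $\mc L(qH)$ is $q(2A_1+3A_2)+(c-1)H$. Let $q\to\infty$ and use
asymptotic Riemann--Roch for nef divisors \cite[Section VI.2]{K1}. By
\eqref{eq-numbers},
\begin{align*}
2\delta(\mu+\sigma)
&\leq\tfrac12(r-1)(2A_1+3A_2)^2+\tfrac12(2A_1+3A_2+\Gamma)^2\\
&=6r\delta+5(H\cdot\Gamma)_S+(\Gamma^2)_S .\qedhere
\end{align*}
\end{proof}

\subsection{Application to the normal bundle}

\begin{notat}
Let $f:S\to X$ be a generically finite morphism from a smooth, connected,
projective surface, and let $H$ be the pullback of the hyperplane class.
On some blowing up $\widetilde S$ of $S$ the Gauss map is a morphism. That
is, the tangent spaces to the affine cone over $f(S)$ extend to a rank $3$
subbundle $\mc T\subset\OO_{\widetilde S}^{\oplus(n+1)}$. Put
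\[
\mc N=\bigl(\OO_{\widetilde S}^{\oplus(n+1)}/\mc T\bigr)(H),\qquad
\Gamma=-c_1(\mc T).
\]
The \emph{polar degrees} $H^2$, $H\cdot\Gamma$, $\Gamma^2$ do not depend on
$\widetilde S$. We call $f$ \emph{generically free} if global sections
generate $f^*T_X/T_S$ at the generic point.
\end{notat}

By generic smoothness, the general member of a family of generically
finite morphisms which dominates $X$ is generically free.

\begin{thm}\label{thm-polar}
With $\Theta$ and $\Theta'$ as in \eqref{eq-theta}, we have
$\Gamma^2+5H\cdot\Gamma\geq\Theta H^2$. If $f$ is generically free, then
$\Gamma^2+5H\cdot\Gamma\geq\Theta'H^2$.
\end{thm}

\begin{proof}
The gradient of $F$ annihilates $\mc T$, so it defines a map
$\psi:\mc N\to\OO(dH)$. Let $\partial\in\mc D$. On an affine open subset
of $\widetilde S$ where $H$ is trivialized, write $f=(f_0,\dots,f_n)$. By
smoothness, $\partial$ extends to a derivation $\widetilde\partial$ of the
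coordinate ring. Consider the vector
$(\widetilde\partial f_0,\dots,\widetilde\partial f_n)$.

Two extensions differ by a vector field, so the resulting vectors agree
modulo $\mc T$. For a unit $u$ we have
$\widetilde\partial(uf)\equiv u\widetilde\partial f$ modulo $\mc T$.
Therefore these vectors patch to a section $\nu_\partial$ of $\mc N$.
Differentiating $F(f)=0$ gives $\psi(\nu_\partial)=-F^\partial(f)$. By
\eqref{eq-onto}, $\psi(H^0(\mc N))$ contains the pullback of every form of
degree $d$.

Apply Proposition~\ref{prop-frob} to a general projection to $\PP^2$, with
$l=d$, $r=n-2$ and $\sigma=0$. This gives the first inequality. The
pullback of $f^*T_X/T_S$ to $\widetilde S$ maps to $\ker\psi$, and this
map is generically an isomorphism. So if $f$ is generically free we can
take $\sigma=n-3$.
\end{proof}

\begin{rmk}\label{rmk-planes}
Equality holds for $S=X\subset\PP^3$, where $\Gamma=(d-1)H$. For a plane
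$\Gamma=0$. So $X$ contains no plane if $\Theta>0$, and the planes in $X$
lie in a proper closed subset if $\Theta'>0$.
\end{rmk}

\begin{cor}\label{cor-ruled}
If $S$ is uniruled, then $K_S\cdot H+3H^2\geq\frac1{11}\Theta H^2$. If also
$f$ is generically free, the same holds with $\Theta'$.
\end{cor}

\begin{proof}
Blowing up does not change $K_S\cdot H$. So we compute on a model
$\widetilde S$ which has a fibration with general fiber $E\cong\PP^1$. In
local coordinates $z_1,z_2$, the expression
$f\wedge f_{z_1}\wedge f_{z_2}$ defines a nonzero section of
$K_{\widetilde S}+3H-\Gamma$. Since $H$ and $E$ are nef,
\[
H\cdot\Gamma\leq K_S\cdot H+3H^2,\qquad
\lambda:=\frac{\Gamma\cdot E}{H\cdot E}\leq3 .
\]
The class $\Gamma-\lambda H$ is orthogonal to $E$, and $E^2=0$. By the
Hodge index theorem $(\Gamma-\lambda H)^2\leq0$. Hence
$\Gamma^2\leq2\lambda H\cdot\Gamma\leq6H\cdot\Gamma$. Now apply
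Theorem~\ref{thm-polar}.
\end{proof}

\section{Projections of a curve with small Hilbert function}
\label{sec-proj}

In this section $C\subset\PP^n$ is any integral curve. Let $L\subset V$ be
a subspace of dimension $s+1$, defined over $\QQ$, with no base point on
$C$. Denote by $C_L\subset\PP^s$ the image of $C$. Denote by
$\Env(L)\subset\PP^s$ the common zero set of the forms of degree $s$
vanishing on $C_L$. Thus the degree of the forms is tied to the dimension
of $L$. Forms of lower degree vanishing on $C_L$ also vanish on $\Env(L)$.

\begin{defn}\label{defn-good}
Let $T$ be an irreducible closed subvariety with
$C_L\subset T\subset\Env(L)$, and let $\CC[T]$ be its homogeneous
coordinate ring. A linear form $x\in V_\QQ$ is \emph{regular on} $T$ if
there are $P\in\Sym^{s+1}L$ and $Q\in\Sym^sL$ such that
\begin{enumerate}
\item $Q$ is not identically zero on $C$, and $Qx=P$ on $C$;
\item $P/Q$ is integral over $\CC[T]$.
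\end{enumerate}
The variety $T$ is \emph{good} if the forms regular on $T$ span $V$.
Otherwise it is \emph{bad}.
\end{defn}

Elements of $L\cap V_\QQ$ are always regular. A subvariety of a good
variety which contains $C_L$ is good. Hence a bad variety of maximal
dimension is an irreducible component of $\Env(L)$.

\begin{prop}\label{prop-proj}
Suppose that $a\geq3$ and $h_C(3a)\leq2^a$. There is a subspace $L$ as
above, with $3\leq s\leq3a$, such that
\begin{enumerate}
\item $C\to C_L$ is birational, and $C_L$ lies in a plane only if $C$ does;
\item every component of $\Env(L)$ containing $C_L$ is good.
\end{enumerate}
\end{prop}

\begin{proof}
If $n\leq a$, take $L=V$. So assume that $n>a$.

Let $L'\subset V$ have dimension $a+2$. Since
$\binom{2a+2}{a+1}>2^a\geq h_C(a+1)$, some nonzero element of
$\Sym^{a+1}L'$ vanishes on $C$. In a general basis of $L'$, a scalar
multiple of it is monic in the last variable. Consider the pairs $(L,x)$,
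with $\dim L=a+1$, such that $x$ satisfies on $C$ a homogeneous monic
equation of degree $a+1$ over $\Sym L$. They form a constructible set,
which we have just seen is dense. So we can choose $L_a$ of dimension
$a+1$, defined over $\QQ$ and satisfying Item (1), for which every $x$ in
a dense open set $V^\circ\subset V$ satisfies such an equation. Item (1)
then holds for every subspace containing $L_a$.

We enlarge $L_a$ one form at a time. Suppose that $L_s$, of dimension
$s+1$, has been constructed and has a bad variety. Let $\beta_s$ be the
maximal dimension of a bad variety, and put $\eta_s=h_{C_{L_s}}(s)$. The
regular forms on each bad component of $\Env(L_s)$ span a proper subspace
of $V$. Choose $x\in V_\QQ\cap V^\circ$ outside these finitely many
subspaces, and put $L_{s+1}=L_s+\CC x$.

The monic equation of $x$ vanishes on $\Env(L_{s+1})$. So projection gives
a finite morphism $\Env(L_{s+1})\to\Env(L_s)$. A variety $T'$ whose image
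$T$ is good is itself good: multiply each $P$ and $Q$ by an element of
$L_s$ not vanishing on $C$. Hence $\beta_{s+1}\leq\beta_s$, where we put
$\beta_{s+1}=0$ if no bad variety remains. We claim that
\begin{equation}\label{eq-dich}
\eta_{s+1}\geq2\eta_s\qquad\text{or}\qquad\beta_{s+1}<\beta_s .
\end{equation}

Suppose that both fail. The restrictions to $C$ of $\Sym^{s+1}L_s$ and of
$x\Sym^sL_s$ each have dimension at least $\eta_s$, so they intersect
nontrivially. This gives a relation $Qx=P$ as in Item (1) of
Definition~\ref{defn-good}. Let $T'\subset\Env(L_{s+1})$ be bad of
dimension $\beta_s$. Its image $T$ is bad of the same dimension, so $T$ is
a component of $\Env(L_s)$. The relation $Qx=P$ has degree $s+1$, so it
holds on $T'$, as does the monic equation. Since $\CC[T]\subset\CC[T']$,
the fraction $P/Q$ is integral over $\CC[T]$. Thus $x$ is regular on $T$,
contrary to its choice. This proves \eqref{eq-dich}.

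Suppose that the construction reaches $s=3a$ and a bad variety remains.
Since $1\leq\beta_{3a}\leq\beta_a\leq a$, the number $\beta_s$ dropped in
at most $a-1$ of the $2a$ steps. Then
$h_C(3a)\geq\eta_{3a}\geq2^{a+1}$, a contradiction.
\end{proof}

\section{Equations of rational curves in $X$}\label{sec-reg}

\begin{thm}\label{thm-reg}
Suppose that $a\geq3$ and $d^2\geq4n+33ad$. Let $C\subset X$ be an
integral curve of geometric genus $0$ with $h_C(3a)\leq2^a$. Assume that
no plane contained in $X$ contains $C$. Then a general hyperplane section
of $C$ imposes independent conditions on forms of degree $(3a-1)d$.
\end{thm}

Fix such a curve, of degree $e$, and let $L$ and $s$ be as in
Proposition~\ref{prop-proj}. Denote by $I_k\subset\Sym^kL$ the space of
forms vanishing on $C_L$, and put $R_k=\Sym^kL/I_k$. The main step is the
following.

\begin{prop}\label{prop-comp}
The curve $C_L$ is an irreducible component of the common zero set of
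$I_d$.
\end{prop}

\begin{proof}
If not, there is an irreducible surface $\Sigma\subset\PP^s$ containing
$C_L$ on which $I_d$ vanishes. Then
\begin{equation}\label{eq-same}
\CC[\Sigma]_k=R_k\qquad\text{for }k\leq d .
\end{equation}
The surface $\Sigma$ is not a plane. Otherwise $C$ would be a plane curve,
and \eqref{eq-same} would give $e>d$, so that the plane of $C$ would lie
in $X$.

Since $d>33a\geq11s$, we have $\Sigma\subset\Env(L)$. Let $T$ be a
component of $\Env(L)$ containing $\Sigma$. It is good. So there is a
basis $x_0,\dots,x_n$ of $V_\QQ$ such that $x_0,\dots,x_s$ span $L$, and
each $x_j$ with $j>s$ equals on $C$ a fraction $P_j/Q_j$ as in
Definition~\ref{defn-good}. In these coordinates write the normalization
of $C$ as $f=(f_0,\dots,f_n)$, where the $f_i$ are binary forms of degree
$e$. Put $M=H^0(\PP^1,\OO(e-1))$ and
\[
b=2s+2,\qquad m=d-b,\qquad\Lambda=d-4s-3>0 .
\]
We construct subspaces $\mc D_1\subset\mc D_0\subset\mc D$. The derivations
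in $\mc D_0$ fix $T$, and those in $\mc D_1$ also fix the functions
$P_j/Q_j$ along $\Sigma$.

\medskip\noindent
\emph{Step 1: fixing $T$.}
Let $G_1,\dots,G_J$ be a basis of $I_s$. Let $\mc D_0$ and $W$ be the
kernel and the image of the linear map
\[
\mc D\to R_s^{\oplus J},\qquad
\partial\mapsto\bigl(G_1^\partial(f),\dots,G_J^\partial(f)\bigr).
\]
Applying $\partial$ to the coefficients of the identity $G_j(f)=0$ gives
\[
G_j^\partial(f)=-\sum_{i=0}^s(G_j)_{x_i}(f)\,f_i^\partial .
\]
So $MW$ lies in the image of a linear map from
$H^0(\PP^1,\OO(2e-1))^{\oplus(s+1)}$, a space of dimension $be$. By Item
(1) of Lemma~\ref{lem-curve},
\begin{equation}\label{eq-cost1}
\dim\mc D/\mc D_0\leq\frac b{m-s+1}\dim R_m\leq\frac b\Lambda\dim R_m .
\end{equation}

\medskip\noindent
\emph{Step 2: fixing the other coordinates.}
Let $\partial\in\mc D_0$ and let $k_0=\ker\partial$, an algebraically
closed subfield of $\CC$. Since $I_s^\partial\subset I_s$, the reduced
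echelon basis of $I_s$ with respect to the monomials is annihilated by
$\partial$. So $I_s$ is defined over $k_0$. Therefore $T$ is the base
change of a variety $T_0$ over $k_0$. The normalization of $\CC[T]$ is the
base change of the normalization of $k_0[T_0]$, and so it is preserved by
$\partial$. It follows that
\[
(P_j/Q_j)^\partial=(Q_jP_j^\partial-P_jQ_j^\partial)/Q_j^2
\]
is integral over $\CC[T]$.

This fraction is homogeneous of degree $1$, and $Q_j$ is not identically
zero on $\Sigma$. So it restricts to a global section of $\OO(1)$ on the
normalization $\Sigma^\nu$, which depends linearly on $\partial$. As
$\partial$ varies in $\mc D_0$, these sections form a subspace
$U_j\subset H^0(\Sigma^\nu,\OO(1))$ with
$Q_j^2U_j\subset\CC[\Sigma]_{2s+1}$. Since $2s+1+\Lambda=m$, we get
\[
Q_j^2\,U_j\,\CC[\Sigma]_\Lambda\subset\CC[\Sigma]_m .
\]
By Item (2) of Lemma~\ref{lem-surf} and \eqref{eq-same},
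$\dim U_j\leq4\Lambda^{-2}\dim R_m$. Let $\mc D_1\subset\mc D_0$ consist of
the derivations for which $(P_j/Q_j)^\partial$ vanishes on $\Sigma$ for all
$j>s$. With \eqref{eq-cost1}, we obtain
\begin{equation}\label{eq-cost2}
\dim\mc D/\mc D_1\leq\frac{b\Lambda+4n}{\Lambda^2}\dim R_m<\dim R_m .
\end{equation}
The last inequality holds because
\[
\Lambda(\Lambda-b)=(d-4s-3)(d-6s-5)>d^2-(10s+8)d\geq d^2-33ad\geq4n .
\]

\medskip\noindent
\emph{Step 3: differentiating the equation of $X$.}
Let $\partial\in\mc D_1$. Differentiating $f_j=(P_j/Q_j)(f)$ gives
\[
f_j^\partial=\sum_{i=0}^s(P_j/Q_j)_{x_i}(f)\,f_i^\partial\qquad(j>s).
\]
Substitute this in $F^\partial(f)=-\sum_{j=0}^nF_{x_j}(f)f_j^\partial$. We
get $F^\partial(f)=\sum_{i=0}^sc_if_i^\partial$, where the $c_i$ are
rational sections of $\OO_{\PP^1}((d-1)e)$ independent of $\partial$.

Let $U\subset R_d$ consist of the elements equal to $F^\partial(f)$ for
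some $\partial\in\mc D_1$. Then $MU\subset\sum_ic_iH^0(\PP^1,\OO(2e-1))$,
so $\dim MU\leq be$. By Item (2) of Lemma~\ref{lem-curve}, the codimension
of $U$ in $R_d$ is at least $\dim R_m$. By \eqref{eq-onto}, it is at most
$\dim\mc D/\mc D_1$. This contradicts \eqref{eq-cost2}.
\end{proof}

The rest is a standard interpolation argument for isolated zeros; compare
\cite{CP}. We use Nadel vanishing in the following form
\cite[Section 9.4]{L}. If $\mathfrak a$ is a nonzero ideal sheaf on $\PP^r$
generated by forms of degree $d$, then its multiplier ideals satisfy
$H^1(\PP^r,\mc J(\mathfrak a^c)(k))=0$ whenever $k+r+1>cd$.

\begin{proof}[Proof of Theorem~\ref{thm-reg}]
Let $\Pi\cong\PP^{s-1}$ be a general hyperplane in $\PP^s$, and let
$\mathfrak a\subset\OO_\Pi$ be generated by $I_d$. By
Proposition~\ref{prop-comp}, the $e$ points of $Z=C_L\cap\Pi$ are isolated
zeros of $\mathfrak a$. The ideal $\mc J=\mc J(\mathfrak a^{s-1})$ is
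trivial away from the zeros of $\mathfrak a$. For $z\in Z$ it is contained
in $\mc J(\mathfrak m_z^{s-1})=\mathfrak m_z$. So each point of $Z$ is an
isolated zero of $\mc J$.

For $k=(3a-1)d\geq(s-1)d$ we have $H^1(\Pi,\mc J(k))=0$. Therefore $Z$
imposes independent conditions on forms of degree $k$. The same holds for
the corresponding hyperplane section of $C$, and then by semicontinuity
for a general one.
\end{proof}

\begin{cor}\label{cor-hilb}
Suppose that $a\geq3$ and $d^2\geq4n+33ad$. Every rational surface
$Y\subset X$ other than a plane satisfies $h_Y(3a)>2^a$.
\end{cor}

\begin{proof}
Suppose that $h_Y(3a)\leq2^a$, and let $C\subset Y$ be a rational curve.
If $C$ lies in a plane, then $\deg C\leq\deg Y$. Otherwise
Theorem~\ref{thm-reg} gives $\deg C\leq\dim\Sym^{(3a-1)d}V$. But a rational
surface contains rational curves of arbitrarily large degree.
\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

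The next proposition holds for every $e$.

\begin{prop}\label{prop-genus}
Let $\pi:S\to B$ be a morphism from a smooth projective surface onto a
smooth curve of genus $g$, with general fiber $E\cong\PP^1$. Let
$f:S\to X$ be a generically finite morphism which maps $E$ birationally to
a curve $C$ of degree $e$. Suppose that a general hyperplane section of
$C$ imposes independent conditions on forms of degree $k$. Then
\[
e(2g-2)\geq\Bigl(\frac\Theta{11}-2k-2\Bigr)H^2 .
\]
If $f$ is generically free, the same holds with $\Theta'$.
\end{prop}

\begin{proof}
The preimage $D\subset S$ of a general hyperplane is a smooth connected
curve of degree $e$ over $B$. By hypothesis, global sections generate the
rank $e$ bundle $\pi_*\OO_D(kH)$ at the point $\pi(E)$. So this bundle has
nonnegative degree. By Riemann--Roch on $D$ and on $B$,
\[
kH^2+1-g(D)\geq e(1-g).
\]
By adjunction, it follows that
\[
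K_S\cdot H+3H^2=2g(D)-2+2H^2\leq(2k+2)H^2+e(2g-2).
\]
Now apply Corollary~\ref{cor-ruled}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
A rational curve $C$ of degree $e\leq2^a/(4a)$ satisfies
$h_C(3a)\leq3ae+1\leq2^a$. Put $k=(3a-1)d$.

We begin with Item (2). Birational stable maps have no nontrivial
automorphisms, so there is a family of them over a dense open subset of
$B$. Complete it to a smooth projective surface $S$ with morphisms
$\pi:S\to B$ and $f:S\to X$. A birational stable map is determined by its
image, so $f$ is generically finite. Thus $\mc H\cdot B=H^2>0$. We have
$\Theta\geq66ad$, so $X$ contains no plane by Remark~\ref{rmk-planes}.
Theorem~\ref{thm-reg} and Proposition~\ref{prop-genus} give
\begin{equation}\label{eq-final}
e(2g-2)\geq(6ad-2k-2)H^2=(2d-2)H^2\geq dH^2 .
\end{equation}

For Item (1), suppose that a sweeping substack is covered by curves of
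genus $g\leq1$. Pull back the universal curve to a covering family of such
curves, compactify, and resolve. This gives a family of surfaces $S\to B$
as above which dominates $X$. Its general member is generically free. We
have $\Theta'\geq66ad$, so by Remark~\ref{rmk-planes} a general ruling of
a general member lies in no plane contained in $X$. Again
Theorem~\ref{thm-reg} and Proposition~\ref{prop-genus} give
\eqref{eq-final}. This contradicts $g\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Given such a map, the normalized images of general lines are birational
stable maps of some degree $e\leq2^a/(4a)$. The closure of this family is
sweeping, unirational and of positive dimension. This contradicts
Theorem~\ref{thm-main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-surf}]
Let $Y\subset X$ be a surface. Item (1) of Lemma~\ref{lem-surf}, applied
to its normalization, gives
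$h_Y(3a)\leq\binom{3a+2}2\deg Y\leq7a^2\deg Y$. So Item (1) follows from
Corollary~\ref{cor-hilb}.

For Item (2), let $f:S\to X$ be generically finite, where $S$ is rational
of Picard number $\rho\leq2^a/d^2$. The image $Y=f(S)$ is rational by
Castelnuovo's theorem, and it is not a plane by Remark~\ref{rmk-planes}.
Put $R=\CC[Y]$. Then $\dim R_{3a}>2^a$ by Corollary~\ref{cor-hilb}.

The surface $S$ is $\PP^2$, or is obtained from a Hirzebruch surface by
blowing up $\rho-2$ points successively. So $S$ and all its invertible
sheaves are defined over an algebraically closed field $k_0\subset\CC$ of
transcendence degree at most $2\rho$. The derivations vanishing on $k_0$
form a subspace of $\mc D$ of codimension at most $2\rho$, and they act on
the section ring of $H$. Let
\[
\psi:\mc N=\OO_S(H)^{\oplus(n+1)}\to\OO_S(dH)
\]
be given by the gradient of $F$. For each such $\partial$ we have a section
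$f^\partial$ of $\mc N$ with $\psi(f^\partial)=-F^\partial(f)$. By
\eqref{eq-onto}, $\psi(H^0(\mc N))$ contains a subspace $U\subset R_d$ of
codimension at most $2\rho$.

Let $y_0,y_1,y_2\in V$ be general and put $l=d-3a$. The requirement
$P\cdot\Sym^l\langle y_0,y_1,y_2\rangle\subset U$ imposes at most
$2\rho\binom{l+2}2\leq\rho d^2\leq2^a$ linear conditions on $P\in R_{3a}$.
So it has a nonzero solution. Proposition~\ref{prop-frob}, with $r=n+1$,
$\Gamma=0$ and $\sigma=0$, gives $(l+1)(l+2)\leq6(n+1)$. But
$l^2>d^2-6ad\geq6n+60ad$, a contradiction.
\end{proof}

\begin{rmk}
Any $e$ distinct points impose independent conditions in degree $e-1$. So
Proposition~\ref{prop-genus} alone excludes uniruled sweeping substacks
when $\Theta'>22e$. It also excludes curves of genus at most $1$ meeting
the birational locus when $\Theta>22e$. For fixed $e$, this locates both
thresholds for $n$ in Question~\ref{ques-main} up to an additive constant.
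\end{rmk}

\begin{rmk}
Question~\ref{ques-main} remains open for $e$ beyond the range of
Theorem~\ref{thm-main}. Corollary~\ref{cor-ruled} still applies, but it
cannot suffice, because $K_S\cdot H/H^2$ is unbounded on polarized rational
surfaces \cite[Section 2]{BR2}. Proposition~\ref{prop-genus} cannot suffice
either, because its hypothesis forces $e\leq\binom{n-1+k}{k}$.
\end{rmk}

\end{document}
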